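# The parametric rate without regularity conditions in logistic regression and exponential families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp finite-sample guarantees for logistic regression require a regular design and a sample size that grows with the signal strength. We show that neither requirement is needed when accuracy is measured in squared Hellinger distance. There is an estimator of the parameter whose error is at most $C(d+t)/n$ with probability $1-e^{-t}$, for every design, parameter and sample size, with $C$ universal. The same holds for every conditional exponential family with $d$ parameters, including canonical generalized linear models, multiclass models with any number of classes, and ordinary exponential families. Misspecification adds only a constant multiple of the approximation error. The maximum likelihood estimator lacks this property: it loses a logarithmic factor in logistic regression, and it is not uniformly consistent over exponential families of dimension four. The proofs rest on a local entropy bound for saturated linear forms and a leave-one-out inequality for the volume of an intersection of convex sets.

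## 1 Introduction

A smooth model with $d$ parameters can be estimated with squared error of order $d/n$ once the sample size $n$ is large enough. The meaning of "large enough" usually depends on the model and on the true parameter. In this work we remove that dependence for logistic regression, and for all other exponential families.

### 1.1 Problem setting and main questions

Let $\mathcal X,\mathcal Y$ be standard Borel spaces, $(\mu_x)_{x\in\mathcal X}$ a measurable family of $\sigma$-finite measures on $\mathcal Y$, and $T:\mathcal X\times\mathcal Y\to\mathbb R^d$ a measurable map. A *conditional exponential family* consists of the densities
$$
p_\theta(y|x)=\exp\big(\langle\theta,T(x,y)\rangle-A_x(\theta)\big),\qquad A_x(\theta)=\log\int e^{\langle\theta,T(x,y)\rangle}\mu_x(dy).\tag{1}
$$
The parameter ranges over a nonempty convex Borel set $\Theta\subset\mathbb R^d$ on which every $A_x$ is finite. We assume nothing else about the model.

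Logistic regression is the case $\mathcal Y=\{-1,1\}$ and $T(x,y)=yx/2$, where $p_\theta(y|x)=\sigma(y\langle\theta,x\rangle)$ with $\sigma(s)=1/(1+e^{-s})$. Poisson regression, softmax regression and conditional random fields also have the form (1). When $\mathcal X$ is a single point, we obtain density estimation in an arbitrary exponential family.

We observe $n$ independent copies of a pair $(X,Y)$ with an arbitrary law $P$. Let $P_\theta$ be the joint law with the same distribution of $X$ and with conditional density $p_\theta$. We measure the error by
$$
h^2(P,P_\theta),\qquad\text{where}\quad h^2(Q,Q')=\int\big(\sqrt{dQ}-\sqrt{dQ'}\big)^2\in[0,2].
$$
This is the squared Hellinger distance between the conditional laws, averaged over a fresh covariate.

The choice of loss calls for a comment. Near the true parameter $\theta^*$ of a regular model, $h^2$ is equivalent to the excess logarithmic risk. For arbitrary designs, the latter risk of a fitted parameter cannot be controlled. In logistic regression, a point of mass $1/n$ far out on the hyperplane orthogonal to $\theta^*$ is often missed by the sample, yet it can make that risk as large as one likes.

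We ask two questions.

1. *Rate.* Is an error of order $d/n$ achievable with no condition on the design, the parameter or the sample size?
2. *Method.* If so, does the maximum likelihood estimator (MLE) achieve it?

### 1.2 Existing results

**Regular designs.** Our starting point is the work of Chardon, Lerasle and Mourtada [CLM24]. Let $B=\max\{e,\|\theta^*\|\}$. For a Gaussian design and a well-specified logistic model, they prove that the MLE has excess risk $O((d+t)/n)$ with probability $1-e^{-t}$, as soon as $n\gtrsim B(d+t)$. Up to factors $\log^4B$, they extend this to designs satisfying a tail condition and two margin conditions. They also show that, even for a Bernoulli design, the MLE may need a sample size exponential in $B$ to exist. The Gaussian case is studied further in [CM26]. General finite-sample theories such as [Spo12, OB21] likewise rely on local curvature and moment conditions.

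**Estimation in Hellinger distance.** The theory of Le Cam and Birgé [LC73, Bir06] gives the rate $d/n$ when the local Hellinger entropy of the model is $O(d)$. Exponential families need not satisfy this condition: in dimension two, they may contain arbitrarily many nearly singular distributions.

The $\rho$-estimators of Baraud, Birgé and Sart [BBS17, BB18] replace metric entropy by VC dimension. They give the rate
$$
\frac{d\log(en/d)+t}{n}\tag{2}
$$
for exponential families without covariates. Baraud and Chen [BC24] obtain (2) for regression models with a scalar natural parameter, including logistic regression. To our knowledge, these are the best available bounds without regularity conditions. For the general model (1), we know of no earlier bound in terms of $d,n,t$ alone. The VC approach is obstructed there, since the sample size needed for uniform convergence can grow with the number of labels [DS14].

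**Logistic regression with arbitrary designs.** Qian, Rakhlin and Zhivotovskiy [QRZ24] construct a predictor outside the model with expected excess logistic risk $O(d\log n/n)$. Chardon, Pathak and Zhivotovskiy [CPZ26] show that for $d\ge3$ the worst-case quantiles of the log-likelihood ratio are of order $d\log(en/d)+t$. One might therefore expect the logarithm in (2) to be necessary.

**Noiseless labels.** Infinite signal strength corresponds to learning a halfspace. There the logarithm can be removed, by a majority vote [Han16] or by the support vector machine [BHMZ20]. Both arguments use classifiers that fit the labels exactly.

### 1.3 Summary of contributions

**Fixed design and density estimation.** Theorem 1 shows that the $\rho$-estimator has total squared Hellinger error $O(d+t)$ at the design points, in every model (1). In particular, every $d$-dimensional exponential family can be estimated at the rate $(d+t)/n$.

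**Random design.** Our main result, Theorem 2, provides an estimator $\widehat\theta\in\Theta$ such that, for every $P$, with probability at least $1-e^{-t}$,
$$
h^2(P,P_{\widehat\theta})\le C\Big(\inf_{\theta\in\Theta}h^2(P,P_\theta)+\frac{d+t}{n}\Big).
$$
This one inequality yields both the Gaussian estimation rate of [CLM24] and the optimal sample complexity of learning halfspaces. It also covers every noise level between the two.

**Maximum likelihood.** Theorem 3 answers the second question in the negative, even for well-specified models.

These results are statistical. The estimators are not computationally efficient, and we do not optimize constants.

### 1.4 Additional related work

Several of our tools have earlier sources. The test statistic and its penalized form are those of [BB18]. Normalizing constants are cancelled by comparing an observation with a simulated one, as in conditional likelihood and noise-contrastive methods [GH12]. Avoiding an unknown exceptional set by random subsampling is the idea of Clarkson and Shor [CS89]. Generating candidates and then selecting by tests is the scheme of [ABH+20]. We pass from leave-one-out bounds to tail bounds by the two-martingale argument of [ACSZ23].

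Theorem 5 is a volume analogue of the fact that a convex program in $\mathbb R^d$ has at most $d$ support constraints [CC05]. Lemma 4 is a nonsymmetric relative of Borell's lemma [Bor74]. We have not seen Theorems 4 and 5 in the literature.

### 1.5 Outline and notation

Section 2 states the main results and Section 3 gives applications. Section 4 presents the proof scheme, whose components are proved in Sections 5–7. Section 8 completes the upper bounds, and Section 9 treats the MLE.

The letters $c,C,C_1,\dots$ denote positive universal constants, and $c,C$ may change from line to line. A constant $C_\eta$ depends only on $\eta$. We write $a_+=\max\{a,0\}$ and $\psi(s)=\tanh(s/4)$. Volumes of subsets of $\Theta$ are taken in its affine hull, which we may assume is not a point.

We fix a countable dense subset $\Theta_0$ of the relative interior of $\Theta$. Each $A_x$ is continuous on that interior and along segments of $\Theta$. By Scheffé's lemma and dominated convergence, the infima of Hellinger distances below are the same over $\Theta_0$ and $\Theta$.

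## 2 Main results

### 2.1 Fixed design and density estimation

Given observations $(x_i,Y_i)_{i\le n}$, define
$$
\Psi(\theta,\theta')=\sum_{i=1}^n\psi\Big(\log\frac{p_{\theta'}(Y_i|x_i)}{p_\theta(Y_i|x_i)}\Big),\qquad \Upsilon(\theta)=\sup_{\theta'\in\Theta_0}\Psi(\theta,\theta').\tag{3}
$$
The statistic $\Psi$ is antisymmetric. A *$\rho$-estimator* is any $\widetilde\theta\in\Theta_0$ with $\Upsilon(\widetilde\theta)\le\inf_{\Theta_0}\Upsilon+1$.

**Theorem 1.** *Let $x_1,\dots,x_n$ be fixed, and let $Y_1,\dots,Y_n$ be independent with arbitrary laws $Q_1,\dots,Q_n$. Denote by $Q_{i,\theta}$ the law with density $p_\theta(\cdot|x_i)$. For every $t\ge0$, with probability at least $1-e^{-t}$,*
$$
\sum_{i=1}^nh^2(Q_i,Q_{i,\widetilde\theta})\le C\Big(\inf_{\theta\in\Theta}\sum_{i=1}^nh^2(Q_i,Q_{i,\theta})+d+t\Big).
$$

For i.i.d. observations without covariates, dividing by $n$ removes the logarithm from (2). The order $(d+t)/n$ cannot be improved for $n\geq d+t$, as the classical Gaussian location model shows.

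### 2.2 Random design

A parameter can be accurate at the observed covariates and inaccurate elsewhere. We therefore use the $\rho$-estimator only to locate a convex set, from which we then sample.

For $z=(x,y)$ and $\theta,\theta'\in\Theta$, set
$$
R_{z,\theta}(y')=\exp\Big(\tfrac12\langle\theta,T(x,y')-T(x,y)\rangle\Big),\qquad D_z(\theta\|\theta')=\frac{\|(R_{z,\theta}-R_{z,\theta'})_+\|}{\|R_{z,\theta'}\|},\tag{4}
$$
with norms in $L^2(\mu_x)$. Since $R_{z,\theta}(y')$ is convex in $\theta$, the function $D_z(\cdot\|\theta')$ is convex. It is finite on $\Theta$ and vanishes at $\theta'$.

Assume $n\ge3$, and take three disjoint blocks of $m=\lfloor n/3\rfloor$ observations. The estimator is built in three steps.

1. **Pilots.** Compute $\rho$-estimators $\widetilde\theta_1,\widetilde\theta_2$ on the first two blocks. For $a\in\{1,2\}$, let $\Omega_a=\{\theta\in\Theta:\|\theta\|\le\|\widetilde\theta_{3-a}\|+1\}$.

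2. **Candidates.** Choose $a\in\{1,2\}$ uniformly, and let $Z_1,\dots,Z_m$ be block $a$. Draw independent $s_1,\dots,s_m\ge0$ with $s_i^2$ uniform on $[0,1]$. Draw $j$ uniformly from $J=\{\lfloor m/2\rfloor,\dots,m-1\}$. Return a uniform point of
$$
\widehat K_j=\big\{\theta\in\Omega_a:\ D_{Z_i}(\theta\|\widetilde\theta_a)\le6s_i\ \text{ for all }i\le j\text{ with }s_i\le1/2\big\},
$$
or return $\widetilde\theta_a$ if this set has volume zero. Independent repetitions give $\theta^{(1)},\theta^{(2)},\dots$

3. **Selection.** With $\Psi$ computed on the third block, let $\widehat\theta=\theta^{(\hat l)}$, where $\hat l$ minimizes
$$
l\mapsto\sup_{k\ge1}\big\{\Psi(\theta^{(l)},\theta^{(k)})-64\log k\big\}+64\log l.\tag{5}
$$

Since $|\Psi|\le m$, only finitely many candidates matter, and the minimum exists.

**Theorem 2.** *For every model (1), every law $P$ and every $t\ge0$, with probability at least $1-e^{-t}$ over the sample and the randomization,*
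$$
h^2(P,P_{\widehat\theta})\le C\Big(\inf_{\theta\in\Theta}h^2(P,P_\theta)+\frac{d+t}{n}\Big).
$$

The estimator does not depend on $t$, on the approximation error or on the law of $X$. It returns a member of the model. No moment of $T$ needs to be finite.

### 2.3 Suboptimality of maximum likelihood

The MLE may fail to exist. We call $\theta$ an *approximate MLE* if its total log-likelihood is within $1$ of the supremum. The next result therefore does not depend on how separated samples are handled.

**Theorem 3.** *There are universal constants $c,C>0$ with the following properties.*

*(a) For $d\ge4$ and $n\ge Cd$, there is a well-specified logistic model with finitely supported design in which, with probability at least $c$, every approximate MLE $\theta$ satisfies*
$$
h^2(P,P_\theta)\ge c\,\frac{d\log(n/d)}{n}.
$$

*(b) For $n\ge2$, there is a four-dimensional exponential family on a finite set, and a member $P$ of it, such that with probability at least $c$ every approximate MLE $\theta$ satisfies $h^2(P,P_\theta)\ge c$.*

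## 3 Applications

### 3.1 Regular designs

Consider the well-specified logistic model. Write $\theta^*=\|\theta^*\|u^*$ with $\|u^*\|=1$, and let
$$
B=\max\{e,\|\theta^*\|\},\qquad H=B^{-3}u^*u^{*\top}+B^{-1}(I_d-u^*u^{*\top}),\qquad\|v\|_H^2=\langle Hv,v\rangle.
$$
The two-dimensional margin condition of [CLM24], with constant $\kappa\ge1$, asks that every unit vector $v$ with $\langle u^*,v\rangle\ge0$ satisfy
$$
\mathbb P\Big(|\langle u^*,X\rangle|\le\frac\kappa B,\ |\langle v,X\rangle|\ge\frac{\max\{B^{-1},\|u^*-v\|\}}{\kappa}\Big)\ge\frac1{\kappa B}.\tag{6}
$$

**Corollary 1.** *Under (6), if $n\ge C_\kappa B(d+t)$, then $\|\widehat\theta-\theta^*\|_H^2\le C_\kappa(d+t)/n$ with probability at least $1-e^{-t}$.*

This is the Gaussian rate at the Gaussian sample size. The corresponding bound for the MLE in [CLM24] uses two further assumptions and loses powers of $\log B$.

*Proof.* Write $\theta-\theta^*=\pm\|\theta-\theta^*\|v$ with $v$ as in (6). We have $\|v\|_H^2\le2B^{-1}\max\{B^{-1},\|u^*-v\|\}^2$. On the event in (6), it follows that $|\langle\theta^*,X\rangle|\le\kappa$ and $\langle\theta-\theta^*,X\rangle^2\ge B\|\theta-\theta^*\|_H^2/(2\kappa^2)$. Conditionally on $X$, the Hellinger distance dominates total variation, so
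$$
h^2(P,P_\theta)\ge\mathbb E\big(\sigma(\langle\theta,X\rangle)-\sigma(\langle\theta^*,X\rangle)\big)^2\ge c_\kappa\min\{B^{-1},\|\theta-\theta^*\|_H^2\}.
$$
Now apply Theorem 2. ∎

### 3.2 Linear classification

Let $\mathcal Y$ be finite, with counting measure, and let $\Theta=\mathbb R^d$. Denote by $\mathrm{err}(\theta)$ the probability that $Y$ is not the unique maximizer of $\langle\theta,T(X,\cdot)\rangle$.

**Corollary 2.** *For every $P$ and any number of classes, with probability at least $1-e^{-t}$,*
$$
\mathrm{err}(\widehat\theta)\le C\Big(\inf_\theta\mathrm{err}(\theta)+\frac{d+t}n\Big).
$$

*Proof.* Fix $\theta$, let $y(x)$ maximize $\langle\theta,T(x,\cdot)\rangle$, and let $P'$ be the law of $(X,y(X))$. Both $h^2(P,P')$ and $\lim_{\lambda\to\infty}h^2(P_{\lambda\theta},P')$ are at most $2\,\mathrm{err}(\theta)$. By Theorem 2, $h^2(P_{\widehat\theta},P')\le C(\mathrm{err}(\theta)+(d+t)/n)$.

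If $y(x)$ is not the unique maximizer for $\widehat\theta$, then $p_{\widehat\theta}(y(x)|x)\le1/2$. The squared distance between the conditional laws at $x$ is then at least $2-\sqrt2$. Hence $\mathrm{err}(\widehat\theta)\le\mathrm{err}(\theta)+2h^2(P_{\widehat\theta},P')$. ∎

Constant-factor agnostic learning of halfspaces is computationally hard under an average-case assumption [Dan16]. An efficient version of Theorem 2 in full generality is therefore unlikely. We leave the well-specified case open.

**Problem 1.** In well-specified logistic regression with an arbitrary design, can the Hellinger rate $(d+t)/n$ be attained in polynomial time?

## 4 Proof scheme and main lemmas

We begin with two standard facts.

**Lemma 1.** *Let $Q,Q'$ be probability measures and $h=h(Q,Q')$.*

*(i) If $|f|\le1$, then $\big|\|f\|_{L^2(Q')}-\|f\|_{L^2(Q)}\big|\le h$ and $|\mathbb E_{Q'}f-\mathbb E_Qf|\le h(2\|f\|_{L^2(Q)}+h)$.*

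*(ii) If $dQ'=e^u\,dQ$, then $\mathbb E_Q\psi(u)\le-h^2/4$ and $\mathbb E_Q\psi(u)^2\le h^2$.*

### 4.1 From likelihood ratios to linear forms

The statistic (3) involves the normalizers $A_x(\theta)$, whose complexity we cannot bound. They cancel in the difference of the log-likelihood ratios at two responses. The next lemma shows that passing to such differences also produces a negative term of order $h^2$.

**Lemma 2.** *Let $dQ'=e^u\,dQ$ with $u$ real-valued, and let $h=h(Q,Q')$. Define the soft rank $S(y)=\int\psi(u(y)-u(y'))\,Q(dy')$. Then, for every $y$,*
$$
\psi(u(y))\le S(y)-\frac{h^2}{11}\big(1-S(y)^2\big),\qquad|\psi(u(y))-S(y)|\le2h.\tag{7}
$$
*Moreover, $\mathbb E_QS=0$ and $\mathbb E_QS^2\le\min\{1/3,9h^2\}$.*

### 4.2 Local entropy of saturated linear forms

In an exponential family, soft ranks are averages of functions $\tanh\langle\theta,v\rangle$. On $n$ points, the VC entropy bound for this class contains a factor $\log n$. Near the origin, that factor disappears.

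**Theorem 4.** *Let $v_1,\dots,v_n\in\mathbb R^d$ and $0<a\le d\le k$. Consider the vectors $(\tanh\langle\theta,v_i\rangle)_{i\le n}$ for which $\sum_i\min\{\langle\theta,v_i\rangle^2,1\}\le k$. Any family of such vectors at mutual Euclidean distances greater than $7\sqrt a$ has at most $(Ck/a)^{5d}$ members.*

Standard empirical process arguments then give the following bound.

**Proposition 1.** *Let $(Y_i,V_i)_{i\le n}$ be independent pairs with $V_i\in\mathbb R^d$. For $\theta$ in a countable subset of $\mathbb R^d$, put*
$$
S_i(\theta)=\mathbb E[\tanh\langle\theta,V_i\rangle\mid Y_i],\qquad\mathcal V(\theta)=\sum_i\mathbb E\tanh^2\langle\theta,V_i\rangle.
$$
*Let $\eta\in(0,1)$ and $t\ge0$. With probability at least $1-e^{-t}$, for all $\theta$ and $l\in\{1,2\}$,*
$$
\Big|\sum_i\big(S_i(\theta)^l-\mathbb ES_i(\theta)^l\big)\Big|\le\eta\mathcal V(\theta)+C_\eta(d+t).
$$

Lemma 2 and Proposition 1 together yield Theorem 1.

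### 4.3 From the sample to the population

For Theorem 2, we first bound the Hellinger distance by the probability of violating a random convex constraint. If $r=\sqrt{p_\theta(\cdot|x)/p_{\theta'}(\cdot|x)}$ and $Q$ has density $p_{\theta'}(\cdot|x)$, then (4) reads
$$
D_{(x,y)}(\theta\|\theta')=\big\|(r/r(y)-1)_+\big\|_{L^2(Q)}.
$$

**Lemma 3.** *Let $dQ'=r^2\,dQ$ with $r>0$, and let $D(y)=\|(r/r(y)-1)_+\|_{L^2(Q)}$. Then $h^2(Q,Q')\le16\,\mathbb E_Q\min\{D^2,1\}$.*

It remains to show that a uniform point satisfying the observed constraints is likely to satisfy a new one. This holds for arbitrary convex constraints.

**Theorem 5.** *Let $\Omega,F_1,\dots,F_j\subset\mathbb R^d$ be convex, with $\Omega$ bounded. Let $K$ be their intersection, and $K^{(i)}$ the intersection with $F_i$ omitted. Then*
$$
\sum_{i=1}^j\Big(1-\frac{\operatorname{vol}K}{\operatorname{vol}K^{(i)}}\Big)\le75d,
$$
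*where a term counts as zero if $\operatorname{vol}K^{(i)}=0$.*

**Proposition 2.** *Let $F_1,\dots,F_m$ be i.i.d. random convex subsets of a bounded convex set $\Omega\subset\mathbb R^d$, with jointly measurable indicators. Put $W(\theta)=\mathbb P(\theta\notin F_1)$ and $K_j=\Omega\cap F_1\cap\dots\cap F_j$. Let $\omega_j$ be the average of $W$ over $K_j$, or zero if $\operatorname{vol}K_j=0$. Then, with $J=\{\lfloor m/2\rfloor,\dots,m-1\}$,*
$$
\mathbb E\exp\Big(\frac14\sum_{j\in J}\omega_j\Big)\le e^{75d}.
$$

We will apply this to constraints centered at an unknown near-optimal parameter. With probability $e^{-O(d+t)}$ in the well-specified case, the sampling step behaves as if it knew that parameter. The selection step pays only the logarithm of the number of trials needed.

## 5 Proofs of the inequalities on Hellinger distances

**Proof of Lemma 1.** The first claim of (i) follows from $\|f(\sqrt{dQ'}-\sqrt{dQ})\|_2\le h$. The Cauchy–Schwarz inequality bounds the difference of the means by $h(\|f\|_{L^2(Q)}+\|f\|_{L^2(Q')})$, which gives the second.

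For (ii), let $r=e^{u/2}$, so that $\mathbb E_Qr^2=1$ and $\mathbb E_Q(r-1)^2=h^2$. Both claims follow from
$$
\psi(u)=\frac{r-1}{r+1}=\frac{r^2-1}4-\frac{(r-1)^2}{4}\cdot\frac{r+3}{r+1}.\qquad∎
$$

**Proof of Lemma 2.** Let $r=e^{u/2}$. We have $\mathbb E_Qr=1-h^2/2\le e^{-h^2/2}$. By Jensen's inequality,
$$
S(y)=\mathbb E_Q\frac{2}{1+r/r(y)}-1\ge\frac2{1+e^{-h^2/2}/r(y)}-1=\psi(u(y)+h^2).
$$
With $a=\psi^{-1}(S(y))$, this gives $\psi(u(y))\le\psi(a-h^2)$. Now $\psi'=(1-\psi^2)/4$, $|(\log\psi')'|\le1/2$ and $h^2\le2$. Hence
$$
\psi(a)-\psi(a-h^2)\ge\frac{h^2}{4e}\big(1-S(y)^2\big),
$$
which proves the first inequality in (7).

The identity $\psi(s)-\psi(s-s')=\psi(s')\big(1-\psi(s)\psi(s-s')\big)$ and Lemma 1(ii) give $|\psi(u(y))-S(y)|\le2\mathbb E_Q|\psi(u)|\le2h$. It follows that $\|S\|_{L^2(Q)}\le3h$.

The mean of $S$ vanishes because $\psi$ is odd. Finally, let $Y_1,Y_2,Y_3$ be independent with law $Q$, and put $k_{ij}=\psi(u(Y_i)-u(Y_j))$. By antisymmetry,
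$$
3\,\mathbb E_QS^2=-\mathbb E[k_{12}k_{23}+k_{23}k_{31}+k_{31}k_{12}].
$$
The multilinear function $-(ab+bc+ca)$ is at most $1$ at the vertices of $[-1,1]^3$, hence on the whole cube. ∎

**Proof of Lemma 3.** Let $I=\mathbb E_Q\min\{D^2,1\}$. We may assume $I<1/2$, since $h^2\le2$. Let $M>0$ be a median of $r$ under $Q$.

If $r(y)\le M$, then $D(y)^2\ge\mathbb E_Q(r/M-1)_+^2$. This happens with probability at least $1/2$, so $\mathbb E_Q(r/M-1)_+^2\le2I$. Next, for every $y$,
$$
D(y)^2\ge\tfrac12\big(M/r(y)-1\big)_+^2\ge\tfrac12\big(1-r(y)/M\big)_+^2.
$$
The last quantity is at most $1$, so $\mathbb E_Q(1-r/M)_+^2\le2I$.

Thus $\|r/M-1\|^2\le4I$ in $L^2(Q)$. Since $\|r\|=1$, we also have $\|r-r/M\|=|1-1/M|\le\|r/M-1\|$. Therefore $h=\|r-1\|\le4\sqrt I$. ∎

## 6 Proofs of the bounds on saturated linear forms

### 6.1 Proof of Theorem 4

We use Haussler's packing bound [Hau95, Corollary 3]. It states that, for $0<\varepsilon\le1$, a class of $[0,1]$-valued functions of pseudo-dimension at most $d$ contains at most $e(d+1)(2e/\varepsilon)^d$ functions that are $\varepsilon$-separated in $L^1$ of a probability measure. The class of functions $i\mapsto(1+\tanh\langle\theta,v_i\rangle)/2$ is an increasing transform of a linear space, so its pseudo-dimension is at most $d$.

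Let $\mathcal P$ be a finite set of parameters whose vectors satisfy the hypotheses. We construct a probability measure $\nu$ and sets $U_\theta$, $\theta\in\mathcal P$, which have large measure and bounded overlap.

**The measure.** Choose $\lambda>0$ with $\lambda\|\theta\|^2\le1$ on $\mathcal P$. For $I\subset\{1,\dots,n\}$, put
$$
\Sigma_I=\lambda I_d+\sum_{i\in I}v_iv_i^\top,\qquad E_I=\{w:w^\top\Sigma_Iw\le9k\}.
$$
Let $p=a/(2k)\le1/2$. Draw $I$ by keeping each index independently with probability $p$, and then draw a uniform point of $E_I$. Let $\nu$ be the law of this point.

Fix $\theta\in\mathcal P$ and let $G=\{i:|\langle\theta,v_i\rangle|\le1\}$. Then $|G^c|\le k$ and $\theta^\top\Sigma_G\theta\le2k$. Hence the ellipsoid
$$
B_\theta=\{w:(w-\theta)^\top\Sigma_G(w-\theta)\le a\}
$$
lies in $E_G$, and so in $E_I$ for every $I\subset G$. For such $I$,
$$
\frac{\operatorname{vol}B_\theta}{\operatorname{vol}E_I}=\Big(\frac a{9k}\Big)^{d/2}\Big(\frac{\det\Sigma_I}{\det\Sigma_G}\Big)^{1/2}\ge\Big(\frac a{9k}\Big)^{d/2}\frac{\det\Sigma_I}{\det\Sigma_G}.
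$$
We have $\mathbb P(I\subset G)\ge(1-p)^k\ge e^{-d}$. By the Cauchy–Binet formula, $\det\Sigma_I$ is a multilinear polynomial in the indicators of $I$, with nonnegative coefficients and degree at most $d$. Hence $\mathbb E[\det\Sigma_I\mid I\subset G]\ge p^d\det\Sigma_G$. Every Borel set $U\subset B_\theta$ therefore satisfies
$$
\nu(U)\ge\Big(\frac pe\Big)^d\Big(\frac a{9k}\Big)^{d/2}\frac{\operatorname{vol}U}{\operatorname{vol}B_\theta}.\tag{8}
$$

**The sets.** Let $w$ be uniform in $B_\theta$, and let $i\notin G$. The variable $\langle w-\theta,v_i\rangle$ has an even unimodal density, which is at most $1/(2|s|)$ at $s$. The event $|\langle w,v_i\rangle|\le p$ places this variable in an interval of length $2p$ at distance at least $1/2$ from zero. Its probability is thus at most $2p$.

The expected number of such indices $i\notin G$ is at most $2pk=a$. Let $U_\theta\subset B_\theta$ be the set where there are at most $2a$ of them. By Markov's inequality, it has at least half the volume of $B_\theta$. By (8),
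$$
\nu(U_\theta)\ge(ca/k)^{3d/2}.\tag{9}
$$

**The overlap.** Fix $w$ and let $L=\{i:|\langle w,v_i\rangle|>p\}$. If $w\in U_\theta$, then
$$
|L|\le k+\frac{9k}{p^2}\le\frac{37k^3}{a^2},\qquad\sum_{i\notin L}\big(\tanh\langle\theta,v_i\rangle-\tanh\langle w,v_i\rangle\big)^2\le a+4\cdot2a=9a.
$$
Suppose $w\in U_\theta\cap U_{\theta'}$ with $\theta\ne\theta'$. The two vectors have squared distance at most $36a$ outside $L$, hence more than $13a$ on $L$. Their entries differ by at most $2$, so their $\ell^1$ distance on $L$ exceeds $6a$.

Apply Haussler's bound with the uniform measure on $L$ and $\varepsilon=(a/k)^3/37$. It shows that $w$ lies in at most $(Ck/a)^{3d}$ of the sets $U_\theta$. Hence $\sum_\theta\nu(U_\theta)\le(Ck/a)^{3d}$, and (9) concludes the proof. ∎

### 6.2 Proof of Proposition 1

We use symmetrization, contraction and Dudley's entropy bound, as in [BLM13, Chapters 11 and 13]. Let $\varepsilon_i$ be independent signs. For $k\ge d$, put
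$$
\mathcal R=\mathbb E\sup_{\mathcal V(\theta)\le k}\Big|\sum_i\varepsilon_i\tanh\langle\theta,V_i\rangle\Big|,\qquad\widehat k=d+2\sup_{\mathcal V(\theta)\le k}\sum_i\tanh^2\langle\theta,V_i\rangle.
$$
Since $\min\{s^2,1\}\le2\tanh^2s$, Theorem 4 applies conditionally on the $V_i$, with $\widehat k$ in place of $k$. Dudley's bound gives
$$
\mathcal R\le C\,\mathbb E\int_0^{\sqrt{\widehat k}}\sqrt{d\log\frac{C\widehat k}{\min\{r^2,d\}}}\,dr\le C\,\mathbb E\sqrt{d\,\widehat k\log(e\widehat k/d)}\le Cd^{1/4}(\mathbb E\widehat k)^{3/4}.
$$
Symmetrization and contraction give $\mathbb E\widehat k\le3k+16\mathcal R$. Considering separately $\mathcal R\le k$ and $\mathcal R>k$, we obtain $\mathcal R\le Cd^{1/4}k^{3/4}$.

By Jensen's inequality, the same bound holds with $S_i(\theta)$ in place of $\tanh\langle\theta,V_i\rangle$. By contraction, it holds with $S_i(\theta)^2$ as well. In both cases the summands are bounded by $1$, and their variances sum to at most $k$.

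Under these conditions, Talagrand's inequality for independent summands [Mas00, Theorem 4] states that the supremum $Z$ of the absolute centered sums satisfies $Z\le2\mathbb EZ+C(\sqrt{kx}+x)$ with probability at least $1-e^{-x}$. Take $k=2^jd$ and $x=t+j+2$, with a union bound over $j\ge0$ and $l\in\{1,2\}$. With probability at least $1-e^{-t}$, each of these suprema is at most
$$
C\big(d^{1/4}k^{3/4}+\sqrt{kx}+x\big)\le\eta k/2+C_\eta(d+t).
$$
For each $\theta$, choose $j$ with $\mathcal V(\theta)\le2^jd\le2\mathcal V(\theta)+d$. ∎

## 7 Proofs of the bounds on intersections of convex sets

### 7.1 A dilation inequality

We use two classical facts. A closed halfspace containing the centroid of a convex body contains at least a fraction $1/e$ of its volume [Grü60]. By the Brunn–Minkowski inequality, a nonzero linear form of a uniform point in a symmetric convex body has an even unimodal density.

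**Lemma 4.** *Let $K\subset K'$ be bounded convex sets of positive volume, with the centroid of $K$ at the origin. If $\delta=1-\operatorname{vol}K/\operatorname{vol}K'$, then*
$$
\operatorname{vol}(K'\cap4K)\ge(1+\delta/24)\operatorname{vol}K.
$$

*Proof.* We may take both sets closed. If $\delta>1/12$, replace $K'$ by $(1-\lambda)K+\lambda K'$, with $\lambda\in(0,1)$ chosen to make $\delta=1/12$. It then suffices to prove the inequality with $\delta/2$ in place of $\delta/24$, assuming $\delta\le1/12$.

Let $N(x)=\inf\{s>0:x\in sK\}$. At almost every $x$, the derivative $\ell_x$ of $N$ exists. It is a linear form with $\ell_x\le N$ and $\ell_x(x)=N(x)$. Let $U,U'$ be independent and uniform in $K'$, and consider the event
$$
E=\{N(U)>4,\ U'\in K,\ \ell_U(U')\ge0\}.
$$
By Grünbaum's inequality, $\mathbb P(E)\ge\mathbb P(N(U)>4)(1-\delta)/e$.

Put $M=(U+U')/2$ and $\zeta=\ell_M(U-M)=-\ell_M(U'-M)$. On $E$, we have $N(M)\ge\ell_U(M)\ge N(U)/2>2$. Consequently, on $E$,
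$$
\zeta\le N(U)-N(M)\le N(M),\qquad-\zeta\le N(U')-N(M)\le0.
$$
Thus $E\subset\{N(M)>2,\ |\zeta|\le N(M)\}$.

Given $M$, the vector $U-M$ is uniform on the symmetric convex set $(K'-M)\cap(M-K')$. The conditional density of $\zeta$ is therefore even and unimodal, and
$$
\mathbb P\big(N(M)>2,\ |\zeta|\le N(M)/2\big)\ge\mathbb P(E)/2.
$$
On the event on the left, both $\ell_M(U)$ and $\ell_M(U')$ exceed $1$. Both points then lie outside $K$, which has probability $\delta^2$. We conclude that
$$
\mathbb P(N(U)>4)\le\frac{2e\delta^2}{1-\delta}\le\frac\delta2.
$$
Hence $(K'\cap4K)\setminus K$ has volume at least $(\delta/2)\operatorname{vol}K'$. ∎

### 7.2 Proof of Theorem 5

Let $\delta_i$ be the $i$-th term of the sum. If $\operatorname{vol}K=0$, the interiors of $\Omega,F_1,\dots,F_j$ have empty intersection. By Helly's theorem, so does a subfamily of at most $d+1$ of them. Every $F_i$ with $\delta_i>0$ belongs to that subfamily, so $\sum_i\delta_i\le d+1$.

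Otherwise, place the origin at the centroid of $K$, and set $L_i=K^{(i)}\cap4K$. Let $\bar x$ be the average of points $x_i\in L_i$, $1\le i\le j$. For each $l$, we have $x_l\in4F_l$ and $x_i\in F_l$ for $i\ne l$. Thus $\bar x\in(1+3/j)F_l$. Also $\bar x\in\Omega\subset(1+3/j)\Omega$. This shows that
$$
\frac1j(L_1+\dots+L_j)\subset(1+3/j)K.
$$
The Brunn–Minkowski inequality gives $\prod_i(\operatorname{vol}L_i)^{1/j}\le(1+3/j)^d\operatorname{vol}K$. By Lemma 4,
$$
\frac1{25}\sum_i\delta_i\le\sum_i\log(1+\delta_i/24)\le\sum_i\log\frac{\operatorname{vol}L_i}{\operatorname{vol}K}\le3d.\qquad∎
$$

### 7.3 Proof of Proposition 2

Let $\xi_j=1-\operatorname{vol}K_j/\operatorname{vol}K_{j-1}\in[0,1]$, with $\xi_j=0$ if the denominator vanishes. All sums below run over $\lfloor m/2\rfloor<j\le m$.

By Fubini's theorem, $\mathbb E[\xi_j\mid F_1,\dots,F_{j-1}]=\omega_{j-1}$. Since $e^{-s}\le1-s/2$ on $[0,1]$, successive conditioning gives
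$$
\mathbb E\exp\sum_j(\omega_{j-1}/2-\xi_j)\le1.\tag{10}
$$

Let $\mathcal G_j$ be the $\sigma$-field of events invariant under permutations of $F_1,\dots,F_j$. The variables $\xi_{j+1},\dots,\xi_m$ are $\mathcal G_j$-measurable. By exchangeability and Theorem 5, $\mathbb E[\xi_j\mid\mathcal G_j]\le75d/j$. We have $e^s\le1+2s$ on $[0,1]$ and $\sum_j1/j\le1$. Conditioning on $\mathcal G_j$ in increasing order of $j$ gives
$$
\mathbb E\exp\sum_j\xi_j\le e^{150d}.\tag{11}
$$
The claim follows from (10), (11) and the Cauchy–Schwarz inequality. ∎

## 8 Proofs of the main results

### 8.1 Proof of Theorem 1

Fix $\bar\theta\in\Theta_0$. For $\theta\in\Theta_0$, write
$$
h_i(\theta)=h(Q_{i,\bar\theta},Q_{i,\theta}),\qquad\mathcal H(\theta)=\sum_ih_i(\theta)^2,\qquad u_{i,\theta}=\log\frac{p_\theta(\cdot|x_i)}{p_{\bar\theta}(\cdot|x_i)}.
$$
Let $g_i=h(Q_i,Q_{i,\bar\theta})$ and $\Delta=\sum_ig_i^2+d+t$. We prove that, with probability at least $1-e^{-t}$,
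$$
\mathcal H(\widetilde\theta)+\sum_i\psi\big(u_{i,\widetilde\theta}(Y_i)\big)^2\le C\Delta.\tag{12}
$$
The theorem follows by the triangle inequality, choosing $\bar\theta$ within $1$ of the infimum. The second term in (12) will be needed for Theorem 2.

**Deviations of the soft ranks.** Draw independent $Y_i'\sim Q_{i,\bar\theta}$, and set $V_i=(T(x_i,Y_i)-T(x_i,Y_i'))/4$. Let $S_i$ be the soft rank of Lemma 2 for the pair $(Q_{i,\bar\theta},Q_{i,\theta})$. The normalizers cancel, so
$$
S_i(Y_i)=\mathbb E\big[\tanh\langle\theta-\bar\theta,V_i\rangle\mid Y_i\big].
$$
We now omit the argument $\theta$. From $|\psi(s-s')|\le|\psi(s)|+|\psi(s')|$ and Lemma 1, we get $\mathcal V(\theta-\bar\theta)\le6\mathcal H+4\sum_ig_i^2$.

Put $\beta_i=\min\{1/2,9h_i^2\}$, so that $h_i^2/4\le\beta_i\le9h_i^2$. Under $Q_{i,\bar\theta}$, the function $S_i$ has mean zero and second moment at most $\beta_i$. By Lemma 1(i), passing to $Q_i$ changes each of these two moments by at most
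$$
g_i(6h_i+g_i)\le\eta h_i^2+C_\eta g_i^2.
$$
Apply Proposition 1 and rescale $\eta$. With probability at least $1-e^{-t}$, for all $\theta\in\Theta_0$,
$$
\sum_iS_i(Y_i)\le\eta\mathcal H+C_\eta\Delta,\qquad\sum_iS_i(Y_i)^2\le\sum_i\beta_i+\eta\mathcal H+C_\eta\Delta.\tag{13}
$$

**A uniform bound on the tests.** We use (7), together with $h_i^2\ge\beta_i/9$ and $\beta_i\le1/2$. On the event (13),
$$
\begin{aligned}
\Psi(\bar\theta,\theta)&\le\sum_iS_i(Y_i)-\frac1{99}\sum_i\beta_i+\frac1{198}\sum_iS_i(Y_i)^2\\
&\le-\frac1{198}\sum_i\beta_i+2\eta\mathcal H+C_\eta\Delta.
\end{aligned}
$$
Take $\eta=1/3200$. Since $\sum_i\beta_i\ge\mathcal H/4$, we obtain $\Psi(\bar\theta,\theta)\le-\mathcal H(\theta)/1600+C\Delta$ for every $\theta\in\Theta_0$.

**Conclusion.** In particular, $\Upsilon(\bar\theta)\le C\Delta$. By antisymmetry,
$$
\mathcal H(\widetilde\theta)/1600-C\Delta\le\Psi(\widetilde\theta,\bar\theta)\le\Upsilon(\widetilde\theta)\le C\Delta+1.
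$$
This bounds the first term of (12). By (7), the second term is at most $2\sum_iS_i(Y_i)^2+8\mathcal H$, evaluated at $\widetilde\theta$. By (13), this is at most $C\Delta$. ∎

### 8.2 Proof of Theorem 2

Since $d\ge1$, it suffices to treat $t\ge1$ and to obtain a failure probability $Ce^{-t}$. Choose $\bar\theta\in\Theta_0$ with $h^2(P,P_{\bar\theta})$ within $1/n$ of the infimum, and set
$$
\Delta=m\,h^2(P,P_{\bar\theta})+d+t.
$$
We first show that, with high probability over the first two blocks, a candidate is accurate with conditional probability at least $e^{-C\Delta}$.

**Ideal constraints.** Fix $a\in\{1,2\}$ and condition on block $3-a$. Then $\Omega=\Omega_a$ is a fixed bounded convex set of positive volume. Let $Z_i=(X_i,Y_i)$ denote block $a$, and write $\widetilde\theta=\widetilde\theta_a$. Define the i.i.d. convex sets
$$
F_i=\{\theta\in\Omega:\ s_i>1/2\ \text{ or }\ D_{Z_i}(\theta\|\bar\theta)\le2s_i\}.
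$$
In the notation of Proposition 2, $W(\theta)=\frac14\mathbb E_P\min\{D_Z(\theta\|\bar\theta)^2,1\}$. Apply Lemma 3 conditionally on $X$, and then Lemma 1(i) to the joint laws. This gives, for $\theta\in\Omega$,
$$
h^2(P_{\bar\theta},P_\theta)\le16\,\mathbb E_{P_{\bar\theta}}\min\{D_Z(\theta\|\bar\theta)^2,1\}\le128\,W(\theta)+32\,h^2(P,P_{\bar\theta}).\tag{14}
$$

**Two events on the data.** Put
$$
e_i=\frac{\|R_{Z_i,\widetilde\theta}-R_{Z_i,\bar\theta}\|}{\|R_{Z_i,\bar\theta}\|}.
$$
We use the notation of Section 8.1 conditionally on the $X_i$, and let $r_i=\exp(u_{i,\widetilde\theta}/2)$. Then
$$
e_i=\|r_i/r_i(Y_i)-1\|_{L^2(Q_{i,\bar\theta})}\le h_i(\widetilde\theta)+|1/r_i(Y_i)-1|.
$$
For $w>0$, we have $\min\{|w-1|,1\}\le3|w-1|/(w+1)$. Hence
$$
\min\{e_i,1\}\le h_i(\widetilde\theta)+3\big|\psi(u_{i,\widetilde\theta}(Y_i))\big|.
$$
The variables $g_i^2$ are i.i.d. in $[0,2]$ with mean $h^2(P,P_{\bar\theta})$. By Chernoff's bound, their sum is at most $2\Delta$ with probability at least $1-e^{-t}$. Thus (12) shows that, with probability at least $1-2e^{-t}$,
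$$
2\sum_i\min\{e_i^2,1\}\le C_1\Delta.\tag{15}
$$
Write $\mathbb P_s$ and $\mathbb E_s$ for probability and expectation over the thresholds $s_i$ alone. By Proposition 2 and Markov's inequality, with probability at least $1-e^{-t}$ over the data,
$$
\mathbb E_s\exp\Big(\frac14\sum_{j\in J}\omega_j\Big)\le e^{75d+t}.\tag{16}
$$

With probability at least $1-6e^{-t}$, both (15) and (16) hold for both values of $a$. Fix such data, and take $a$ to be a block whose pilot has the smaller norm. Then $\widetilde\theta\in\Omega$.

**Comparison of volumes.** Call the thresholds *admissible* if $e_i\le s_i$ whenever $s_i\le1/2$. By (15),
$$
\mathbb P_s(\text{admissible})=\prod_i\big(1-\min\{e_i^2,1/4\}\big)\ge e^{-C_1\Delta}.
$$
By (16), $\mathbb P_s(\sum_{j\in J}\omega_j>C_2\Delta)\le e^{-C_1\Delta}/2$ for a large enough $C_2$. So, with probability at least $e^{-C_1\Delta}/2$, the thresholds are positive and admissible, and $\sum_{j\in J}\omega_j\le C_2\Delta$. For such thresholds, we claim that
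$$
\widetilde\theta+\tfrac19(\widehat K_j-\widetilde\theta)\subset K_j\subset\widehat K_j.\tag{17}
$$

Consider an index $i$ with $s_i\le1/2$, and omit $Z_i$ from the notation. We have $\|R_{\widetilde\theta}-R_{\bar\theta}\|\le s_i\|R_{\bar\theta}\|$, so $\|R_{\widetilde\theta}\|/\|R_{\bar\theta}\|\in[1/2,3/2]$. If $\theta\in F_i$, then
$$
\|(R_\theta-R_{\widetilde\theta})_+\|\le3s_i\|R_{\bar\theta}\|\le6s_i\|R_{\widetilde\theta}\|,
$$
which proves the second inclusion. Conversely, suppose $D(\theta\|\widetilde\theta)\le6s_i$. By convexity, $\theta'=\widetilde\theta+(\theta-\widetilde\theta)/9$ satisfies $D(\theta'\|\widetilde\theta)\le2s_i/3$. Hence
$$
\|(R_{\theta'}-R_{\bar\theta})_+\|\le\tfrac23s_i\|R_{\widetilde\theta}\|+s_i\|R_{\bar\theta}\|\le2s_i\|R_{\bar\theta}\|,
$$
which proves the first.

The set $\widehat K_j$ has positive volume, because the functions $D_{Z_i}(\cdot\|\widetilde\theta)$ vanish and are continuous at $\widetilde\theta$. By (17), the uniform law on $\widehat K_j$ is at least $9^{-d}$ times the uniform law on $K_j$.

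If $j$ is uniform in $J$ and $\theta$ is uniform in $K_j$, the mean of $W(\theta)$ is at most $2C_2\Delta/m$. Thus $W(\theta)\le4C_2\Delta/m$ with probability at least $1/2$. Combine this with (14), and recall that block $a$ is chosen with probability $1/2$. Given the data, each candidate satisfies
$$
h^2(P,P_\theta)\le C\Delta/m\tag{18}
$$
with probability at least $9^{-d}e^{-C_1\Delta}/8\ge e^{-C_3\Delta}$.

**Selection.** Let $l$ be the first index whose candidate satisfies (18). With probability at least $1-e^{-t}$, we have $l\le\lceil te^{C_3\Delta}\rceil$, and so $\log l\le C\Delta$.

Condition on the first two blocks and the candidates. Put
$$
g=h(P,P_{\theta^{(l)}}),\qquad h_k=h(P_{\theta^{(l)}},P_{\theta^{(k)}}),\qquad f_k=\psi\big(\log(p_{\theta^{(k)}}/p_{\theta^{(l)}})\big).
$$
Lemma 1 gives $\mathbb E_Pf_k\le-h_k^2/8+9g^2$ and $\mathbb E_Pf_k^2\le2h_k^2+2g^2$. Since $e^s\le1+s+s^2$ for $|s|\le1$,
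$$
\log\mathbb E_Pe^{f_k/32}\le\tfrac1{32}\big(-h_k^2/16+10g^2\big).
$$
Let $b=10mg^2+32t$. By Markov's inequality and a union bound, with probability at least $1-2e^{-t}$ over the third block,
$$
\Psi(\theta^{(l)},\theta^{(k)})\le-mh_k^2/16+b+64\log k\qquad\text{for all }k\ge1.
$$
On this event, the criterion (5) at $l$ is at most $b+64\log l$. At $\hat l$, taking $k=l$ in (5) and using antisymmetry, it is at least $mh_{\hat l}^2/16-b-64\log l$. Therefore
$$
mh_{\hat l}^2\le32(b+64\log l)\le C\Delta.
$$
The triangle inequality and $m\ge n/5$ complete the proof. ∎

## 9 Suboptimality of maximum likelihood: proof of Theorem 3

Both constructions use the vectors
$$
a_j=(1,j,j^2,0),\qquad b_j=(2,2j,2j^2,1),\qquad1\le j\le N.
$$
The first three coordinates of $\theta$ can make $j\mapsto\langle\theta,a_j\rangle$ any quadratic polynomial, and $\langle\theta,b_j\rangle=2\langle\theta,a_j\rangle+\theta_4$. To fit one rare observation at $a_j$ without penalty at $b_j$, the MLE lowers $\theta_4$. This biases its predictions on the bulk of the distribution.

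### 9.1 Logistic regression

Let $k=\lfloor d/4\rfloor$, $N=\lfloor n/k\rfloor$, $s=\log N$ and $\gamma=(8Ns)^{-1/2}$. The covariate lies in one of $k$ orthogonal copies of $\mathbb R^4$, chosen uniformly. Within this block it is, with probability $1/3$ each, a uniform $a_j$, a uniform $b_j$, or $o=(0,0,0,\gamma)$. In every block, take $\theta^*=(-s,0,0,s)$. The label $+1$ then has probability $1/(N+1)$ at each $a_j$ and $b_j$.

Fix a block. Let $E_j$ be the event that, in this block:

- there is exactly one observation at $a_j$, with label $+1$;
- there is exactly one observation at $b_j$, with label $-1$;
- all observations at the other $a_i$ and $b_i$ have label $-1$.

This asks $n-2$ observations to avoid a set of probability $\pi\le4/(3kN)\le8/(3n)$. Thus
$$
\mathbb P(E_j)=\frac{n(n-1)}{(3kN)^2}\cdot\frac N{(N+1)^2}\,(1-\pi)^{n-2}\ge\frac cN.
$$
The events $E_j$ are disjoint, so their union has probability at least $c$.

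Let $n_0$ be the number of observations at $o$. Let $\chi$ be the square of the sum of their labels divided by $n_0$, with $\chi=0$ if $n_0=0$. We have $\mathbb E[n_0\mid E_j]\le n/(3k(1-\pi))\le N$, and hence
$$
\mathbb E[\chi\mid E_j]\le1+N(\gamma s)^2/4=1+s/32.
$$
Call the block *bad* if some $E_j$ holds and $\chi\le2+s/16$. By Markov's inequality, this has probability at least $c/2$.

On $E_j$, write $q=\langle\theta,a_j\rangle$. The observations at $a_j$ and $b_j$ contribute at least $(-q)_++(2q+\theta_4)_+\ge\theta_4/2$ to the negative log-likelihood. Those at $o$ contribute at least $n_0\log2-\chi$, because the $\chi^2$ divergence dominates the Kullback–Leibler divergence.

On the other hand, take $\theta_4=0$ and $\langle\theta,a_i\rangle=-\lambda(i-j)^2$. As $\lambda\to\infty$, the negative log-likelihood of the block tends to $(n_0+2)\log2$. The likelihood factorizes over blocks. On a bad block, every approximate MLE therefore satisfies
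$$
\theta_4/2\le2\log2+1+\chi\le5+s/16.
$$
When $n/d$ is large enough, this forces $\theta_4\le s/2$.

The fitted log-odds at $o$ is then at most $\gamma s/2$, while the true value is $\gamma s\le1$. So each bad block contributes at least $c(\gamma s)^2/k\ge cs/n$ to $h^2(P,P_\theta)$. The expected fraction of bad blocks is bounded below by a constant. With constant probability there are thus at least $ck$ of them, which proves (a).

### 9.2 Density estimation

Choose $N$ so large that $s=\log(2nN)\ge40n$. Let $\mathcal Y\subset\mathbb R^4$ consist of the $a_j$, the $b_j$, and the points $o_0=0$ and $o_1=(0,0,0,4/s)$. Let $P$ give mass $e^{-s}$ to each $a_j$ and $b_j$, and split the remaining mass $1-1/n$ equally between $o_0$ and $o_1$. Take $\mu=P$ and $T(y)=y$, and write $u(y)=\langle\theta,y\rangle-A(\theta)$ for the log-density.

With probability $\frac12(1-1/n)^{n-1}\ge1/(2e)$, exactly one observation lies outside $\{o_0,o_1\}$, and it equals some $a_j$. We work on this event.

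Suppose that $|u(o_0)|\le1$ and $|u(o_1)|\le1$. Then $|A(\theta)|\le1$ and $|\theta_4|\le s/2$. Since
$$
s\ge u(b_j)=2u(a_j)+\theta_4+A(\theta),
$$
we get $u(a_j)\le3s/4+1/2$. The log-likelihood is then at most $3s/4+n$.

Now take $\theta_4=-s$ and $\langle\theta,a_i\rangle=s-\lambda(i-j)^2$, and let $\lambda\to\infty$. In the limit $e^{A(\theta)}\le3$, so the supremum of the log-likelihood is at least
$$
s-4(n-1)-n\log3\ge s-6n>3s/4+n+1.
$$
Every approximate MLE therefore has $|u(o_i)|>1$ for some $i\in\{0,1\}$. As $P(o_i)\ge1/4$, we obtain $h^2(P,P_\theta)\ge(1-e^{-1/2})^2/4$, which proves (b). ∎
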